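\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\Ad{{\mathbb A}}
\def\I{\mathcal{I}}
\def\OO{\mathcal{O}}
\def\LL{\mathcal{L}}
\def\Rg{\mathcal{R}}
\def\Zo{\mathcal{Z}}
\def\Sg{\mathfrak{S}}
\def\fin{\mathrm{fin}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\vol}{\operatorname{vol}}

\title[Integral transformations with prescribed invariant factors]{The number of integral linear transformations with given invariant factors}
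\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain an asymptotic formula for the number of integer matrices of norm at most $T$ in an arbitrary rational conjugacy class. The number is asymptotic to $c\,T^a(\log T)^{r-1}$, where $2a$ is the dimension of the class, $r$ is the number of irreducible factors of the minimal polynomial, and $c$ is a product of local densities and an explicit rational number. Eskin, Mozes and Shah treated irreducible characteristic polynomials in 1996, and later work extended their theorem to cyclic matrices. We also determine the asymptotic number of integral linear transformations defined on a subspace with any given invariant factors. As an application, we count nilpotent integer matrices of each Jordan type, with the constant in closed form.
\end{abstract}
\maketitle

\section{Introduction}

Fix integers $n\geq k\geq 1$. We write $M_{n,k}(R)$ for the $n\times k$ matrices over a ring $R$, and $I_{n,k}$ for the matrix of the inclusion of $R^k$ in $R^n$ as the first $k$ coordinates. A matrix $B\in M_{n,k}(K)$ over a field $K$ represents a linear transformation defined on the subspace $K^k$ of $K^n$. Its \emph{invariant factors} are the monic polynomials $p_1\mid p_2\mid\cdots\mid p_k$ on the diagonal of the Smith normal form of $xI_{n,k}-B$. The product $\delta_j=p_1\cdots p_j$ is the greatest common divisor of the $j\times j$ minors of this polynomial matrix. When $k=n$, the invariant factors determine the conjugacy class of $B$.

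Over a finite field, the number of matrices with given invariant factors is known exactly. For $k=n$ this is a formula of Philip Hall \cite[Sec.~1.10]{Stanley}, and the general case is due to Ram \cite{Ram}. We consider the same problem over the integers. Let $\I=(p_1,\ldots,p_k)$ be a tuple of monic polynomials in $\ZZ[x]$, each dividing the next. Assume that $d=\deg(p_1\cdots p_k)$ is at most $k$, with equality if $k=n$. These are the tuples that occur for integer matrices. Given a norm on $M_{n,k}(\RR)$, put
$$
N(n,k;\I;T):=\#\{B\in M_{n,k}(\ZZ):\|B\|\leq T,\ B \mbox{ has invariant factors }\I\mbox{ over }\QQ\}.
$$

The square case has a long history. Eskin, Mozes and Shah \cite{EMS} proved that $N(n,n;\I;T)\sim cT^{n(n-1)/2}$ when the characteristic polynomial is irreducible. Powers of $\log T$ appear when it is reducible. Squarefree polynomials were treated by Oh and Shah \cite{OS} for $n=2$, by Shapira and Zheng \cite{SZ} when the roots are integers, and by Zhang \cite{Zhang}. Recently Luo, Song and Zeng \cite{LSZ} obtained the asymptotic formula for an arbitrary characteristic polynomial, also over number fields. In all these results the main term comes from the cyclic class, for which $p_1=\cdots=p_{n-1}=1$. For the noncyclic classes, \cite{LSZ} gives bounds. A general class is not closed, it can contain infinitely many $\GL_n(\ZZ)$-orbits, and its centralizer need be neither abelian nor reductive.

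Our main result is Theorem~\ref{th:main}, which states that for every conjugacy class and every norm,
\begin{equation}\label{eq:intro}
N(n,n;\I;T)\sim c(\I)\,T^{a}(\log T)^{r-1},\qquad a=\binom n2-\sum_{j<n}\deg\delta_j .
\end{equation}
Here $r$ is the number of irreducible factors of $p_n$, counted with multiplicity, and $c(\I)>0$ is given in \eqref{eq:c}. In Section~\ref{sec:rect} we deduce the formula for all $k<n$ (Theorem~\ref{th:rect}). It has the same shape as the formula in \cite{Ram}, with a height zeta value of a Grassmannian in place of a $q$-binomial coefficient. In Section~\ref{sec:nil} we evaluate $c(\I)$ for matrices with integer eigenvalues, and in particular for every nilpotent class.

The proof treats all the integral orbits in a class together. We average the counting function over the space of lattices, as in \cite{DRS,EM}, and compute its mass with Tamagawa measures, as in \cite{BR}. The logarithms arise from the volume of a chamber of a zonotope. In the cyclic case this chamber, and the resulting factorials in $c(\I)$, were found in \cite{LSZ}. Related polytopes occur in the trace formula \cite{Ch}. We prevent escape of mass by computing the mean number of short vectors, an idea applied to tori in \cite{ELMV}. It works here because a centralizer has only finitely many orbits on vectors. Finally, after dividing the matrices by $T$, we obtain in the limit a measure invariant under the centralizer of a nilpotent matrix. That group is large enough for Ratner's theorem to identify the measure. None of the earlier counting theorems for integer matrices is used.

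\section{Preliminaries and Notation}

Until Section~\ref{sec:rect} we take $k=n$. The letter $\ell$ denotes a prime, $\Ad$ is the ring of adeles of $\QQ$, and $[i]=\{1,\ldots,i\}$. We put $G=\GL_n$, $L=\log T$ and $F(q,m)=\prod_{j=1}^m(1-q^{-j})$. Implied constants may depend on $\I$ and on the norm.

\begin{definition}
Put $p_0=1$. For each $m\in[n]$, factor $p_{n+1-m}/p_{n-m}$ into monic irreducibles over $\QQ$, and record a pair $(f,m)$ for each factor $f$, with multiplicity. The resulting pairs $(f_1,m_1),\ldots,(f_r,m_r)$ are the \emph{blocks} of $\I$. We number them so that $m_1\geq\cdots\geq m_r$ and equal blocks are consecutive. Equal blocks are said to have the same \emph{type}.
\end{definition}

Let $t$ be the number of types, $\tau(i)$ the type of block $i$, and $e_\tau$ the number of blocks of type $\tau$. Let $K_i=\QQ[x]/(f_i)$ have degree $d_i$, and let $\rho_i$ be the residue of $\zeta_{K_i}$ at $1$. We also write $K_\tau$ and $\rho_\tau$, and we denote Euler factors at $\ell$ by $\zeta_{K,\ell}$. Set
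\begin{equation}\label{eq:kappa}
\kappa=\frac{d_1\cdots d_r}{d_1+\cdots+d_r}\prod_{j=2}^r\Big(\sum_{i=1}^r d_i\min(m_i,m_j)\Big).
\end{equation}

Write $q_l=p_{n+1-l}=\prod_{m_i\geq l}f_i$. We identify $V=\bigoplus_l\QQ[x]/(q_l)$ with $\QQ^n$ using the monomial bases, and let $\gamma\in M_n(\ZZ)$ be multiplication by $x$. Let $E$ be the algebra of rational matrices commuting with $\gamma$, and $H\subseteq G$ its group of units, viewed as an algebraic group. Then $\dim H=\sum_i d_im_i^2=n^2-2a$, with $a$ as in \eqref{eq:intro}.

The conjugacy class $\OO=G/H$ carries the symplectic form whose value on $[Y,A]$ and $[Y',A]$ at $A$ is $\operatorname{tr}(A[Y,Y'])$. Its top exterior power $\omega$ is an invariant volume form defined over $\QQ$. In particular $H$ is unimodular. Define
$$
\sigma_\ell=\int_{\OO(\QQ_\ell)\cap M_n(\ZZ_\ell)}|\omega|_\ell,\qquad
\sigma_\infty=\lim_{T\to\infty}T^{-a}\int_{A\in\OO(\RR),\,\|A\|\leq T}|\omega|_\infty,
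$$
and
\begin{equation}\label{eq:c}
\Sg=\prod_{i=1}^r\rho_i\prod_\ell\frac{\sigma_\ell}{(1-\ell^{-1})\prod_{i=1}^r\zeta_{K_i,\ell}(1)},
\qquad c(\I)=\frac{\kappa}{\prod_\tau e_\tau!}\,\Sg\,\sigma_\infty .
\end{equation}
We shall see that these quantities are finite and positive.

For $J\subseteq[r]$, let $q_{J,l}$ be the product of the $f_i$ with $i\in J$ and $m_i\geq l$, and put
$$
V_J=\bigoplus_l\{v\in\QQ[x]/(q_l):q_{J,l}\,v=0\}.
$$
This subspace depends only on the number of blocks of each type in $J$. We abbreviate $J\cup\{i\}$ to $J+i$. A triple $(J;i,j)$ is \emph{admissible} if $i,j$ are distinct indices outside $J$ with $m_i\leq m_j$. The first part of the next lemma is classical \cite{FHL}.

\begin{lemma}\label{lem:sub}
\begin{enumerate}
\item The $E$-submodules of $V$ are exactly the $V_J$.
\item The quotient of $E$ by its radical $\mathfrak r$ has the form $\prod_\tau M_{\mu_\tau}(K_\tau)$. The characters of $H$ defined over $\QQ$ have a basis $(\psi_\tau)$ such that the determinant of $H$ on $V_J$ is $\prod_{i\in J}\psi_{\tau(i)}$.
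\item If $(J;i,j)$ is admissible, then $f_j(\gamma)$ induces an isomorphism
$V_{J+i+j}/V_{J+j}\to V_{J+i}/V_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2) we may consider one primary component $\bigoplus_l\QQ[x]/(f^{\lambda_l})$. The columns of the partition $\lambda$ have lengths $m_i$, where $f_i=f$. An $E$-submodule is stable under the projections, so it is a sum of submodules of the summands, say of lengths $\nu_l$. Such a sum is stable under all maps between summands exactly when $\nu$ and $\lambda-\nu$ are weakly decreasing. This means that $\nu$ consists of some of the columns of $\lambda$, which proves (1).

The algebra $E/\mathfrak r$ has one matrix factor for each distinct part of $\lambda$, of size equal to its multiplicity. There are as many distinct parts as distinct column lengths. The determinants of $H$ on the corresponding simple modules form a basis of its characters. The composition factors of $V_{J+i}/V_J$ are the simple modules belonging to the distinct values among $\lambda_1,\ldots,\lambda_{m_i}$, each occurring once. Hence the determinant $\psi_{\tau(i)}$ on this quotient is independent of $J$, and the $\psi_\tau$ arise from that basis by a unitriangular substitution.

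For (3), note that in the summands with $l\leq m_j$, multiplication by $f_j$ maps $V_{J+i+j}$ onto $V_{J+i}$ and $V_{J+j}$ onto $V_J$. In the other summands all four spaces agree. So the induced map is a surjection between spaces of dimension $d_im_i$.
\end{proof}

The next lemma describes $\OO$ as an induced class, in the sense of \cite{LS}. Let $\OO_i$ be the class of rational matrices of size $n_i=d_im_i$ with minimal polynomial $f_i$, with its volume form. Put $C_\ell=G(\ZZ_\ell)$ and $C_\infty=\mathrm O_n(\RR)$, with probability Haar measures, and put
$$
\vol_\ell=\frac{F(\ell,n)}{\prod_iF(\ell,n_i)},\qquad
\vol_\infty=\frac{\prod_{j\leq n}\pi^{j/2}/\Gamma(j/2)}{\prod_i\prod_{j\leq n_i}\pi^{j/2}/\Gamma(j/2)} .
$$

\begin{lemma}\label{lem:ind}
Arrange the blocks in any order, and let $\mathfrak n$ be the space of strictly block upper triangular matrices with block sizes $n_i$ in this order. There is $\theta\in\QQ^\times$ such that, at every place $v$,
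$$
\int_{\OO(\QQ_v)}\Phi\,|\omega|_v=|\theta|_v\vol_v\int_{C_v}\int_{\prod_i\OO_i(\QQ_v)}\int_{\mathfrak n(\QQ_v)}\Phi\big(c(Y+Z)c^{-1}\big)\,dZ\,dY\,dc
$$
for all measurable $\Phi\geq0$, where $Y$ is block diagonal. For almost all $(Y,Z)$ we have $Y+Z=g\gamma g^{-1}$, where $g$ carries the flag of the $V_J$, with $J$ an initial segment of the chosen order, to the standard flag.
\end{lemma}
\begin{proof}
Let $P$ be the stabilizer of this flag. In an adapted rational basis, $\gamma$ lies in the irreducible $P$-variety $\mathcal Y=\prod_i\OO_i+\mathfrak n$. We have $H\subseteq P$ and
$$
\dim\mathcal Y=\dim P-\sum_i d_im_i^2=\dim P/H .
$$
So the $P$-orbit of $\gamma$ is open in $\mathcal Y$, and $\OO$ is open in $G\times^P\mathcal Y$. The group $P$ scales $dY\,dZ$ by its determinant on $\mathfrak n$, which is the inverse of its determinant on the tangent space of $G/P$. We therefore obtain an invariant volume form on $G\times^P\mathcal Y$, and it must be a rational multiple of $\omega$. Since $C_v$ is transitive on the flag variety, which has volume $\vol_v$, the formula follows.
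\end{proof}

Each $\OO_i$ is closed, so $0<\sigma_\ell<\infty$. For large $\ell$, the integral points of $\OO_i(\QQ_\ell)$ form one $\GL_{n_i}(\ZZ_\ell)$-orbit with stabilizer $\GL_{m_i}(\ZZ_\ell[x]/(f_i))$. Counting modulo $\ell$ gives
\begin{equation}\label{eq:sigma}
\sigma_\ell=\frac{F(\ell,n)}{\prod_i\prod_{\mathfrak l\mid\ell}F(N\mathfrak l,m_i)}\qquad(\ell\mbox{ large}),
\end{equation}
where $\mathfrak l$ runs over the primes of $K_i$. Thus the Euler factors in \eqref{eq:c} are $1+O(\ell^{-2})$.

We shall also need a polytope. Put $b_{ij}=d_id_j\min(m_i,m_j)$ and $b(J)=\sum_{i\in J,\,j\notin J}b_{ij}$, and let
$$
\Zo=\Big\{x\in\RR^r:\ \sum_{i=1}^r x_i=0,\ \ \sum_{i\in J}x_i\geq-\tfrac12b(J)\mbox{ for all }J\Big\}.
$$

\begin{lemma}\label{lem:zono}
With respect to $dx_1\cdots dx_{r-1}$, the part of $\Zo$ where the coordinates of each type are in increasing order has volume $\kappa/\prod_\tau e_\tau!$.
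\end{lemma}
\begin{proof}
By symmetry it suffices to show that $\Zo$ has volume $\kappa$. It is the centered zonotope of the complete graph with edge multiplicities $b_{ij}$, so its volume is the number of spanning trees of that graph \cite[Sec.~2]{Post}. Consider the operator
$$
(\Delta x)_i=d_i^{-1}\sum_jb_{ij}(x_i-x_j).
$$
By the matrix-tree theorem, the product of its nonzero eigenvalues is the number of trees times $\sum d_i/\prod d_i$. For $2\leq j\leq r$, take the vector with entries $1$ before position $j$, entry $-(d_1+\cdots+d_{j-1})/d_j$ in position $j$, and zeros afterwards. It is an eigenvector with eigenvalue $\sum_id_i\min(m_i,m_j)$. This gives \eqref{eq:kappa}.
\end{proof}

\section{Local estimates}

For real $s\neq0$, let $\gamma_s$ be the direct sum of the companion matrices of the polynomials $s^{\deg q_l}q_l(x/s)$. As $s\to0$ it tends to a nilpotent matrix $\gamma_0$. Let $\OO_s$ be the $G(\RR)$-class of $\gamma_s$ and $\omega_s$ its symplectic measure. All these classes have dimension $2a$. The measure $\omega_{1/T}$ is $T^{-a}$ times the image of $|\omega|_\infty$ under $A\mapsto A/T$. Limits of the following kind are familiar from \cite{BV}. We include a proof of the version we need.

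\begin{proposition}\label{prop:real}
As $s\to0^+$, the measures $\omega_s$ converge vaguely to $\omega_0$ on $M_n(\RR)$. Given $\Phi\in C_c(M_n(\RR))$ and $\delta>0$, there is a compact set $\mathcal K\subseteq G(\RR)$ such that, for small $s$, the integral of $|\Phi|\,d\omega_s$ outside $\{g\gamma_sg^{-1}:g\in\mathcal K\}$ is less than $\delta$.
\end{proposition}
\begin{proof}
We first show that the ball of radius $T\geq1$ in $\OO(\RR)$ has measure $O(T^a)$. The proof of Lemma~\ref{lem:ind} applies over $\RR$, with blocks formed from the real irreducible factors. A linear factor gives a class consisting of one point. So it suffices to prove the bound $O(T^{m^2})$ for the symmetric space $\{Y\in M_{2m}(\RR):Y^2=-1\}$. Every such $Y$ is orthogonally conjugate to a matrix
$$
\bigoplus_{j=1}^m\begin{bmatrix}0&-e^{2u_j}\\ e^{-2u_j}&0\end{bmatrix},\qquad u_1\geq\cdots\geq u_m\geq0 .
$$
By the polar integration formula \cite[Sec.~8.1]{Schl}, the invariant measure has density $O\big(\exp\sum_j2(2m+1-2j)u_j\big)$ in these coordinates. Integrating over $u_1\leq L/2+O(1)$ gives the bound.

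It follows that the $\omega_s$ are locally uniformly bounded, and that any vague limit gives mass $O(\epsilon^a)$ to the ball of radius $\epsilon$. If $X$ is in the support of such a limit, then $x^{\deg\delta_j}$ divides all $j\times j$ minors of $xI_n-X$. Hence $X$ is nilpotent, and either $X\in\OO_0$ or its class has dimension $2a'<2a$. An invariant measure on a nilpotent class of dimension $2a'$ is homogeneous of degree $a'$. So the smaller classes carry no mass.

Now let $E_0$ be the centralizer of $\gamma_0$ in $M_n(\RR)$, and let $\mathfrak s$ be a complementary subspace. Suppose that $X_s\in\OO_s$ tends to $\gamma_0$. The spaces $\{g:X_sg=g\gamma_s\}$ have dimension $\dim E_0$, so they converge to $E_0$. They therefore meet $1+\mathfrak s$ in a single point, which tends to $1$. Thus the maps $Y\mapsto(1+Y)\gamma_s(1+Y)^{-1}$, for small $Y\in\mathfrak s$, are charts covering all points of $\OO_s$ near $\gamma_0$. In these charts the density of $\omega_s$ is continuous in $(s,Y)$. By invariance, every limit equals $\omega_0$. The last assertion follows by covering a large compact subset of $\OO_0$ with finitely many conjugates of these charts.
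\end{proof}

In particular, $\sigma_\infty=\omega_0\{\|X\|\leq1\}$, since spheres are null for the homogeneous measure $\omega_0$.

Choose a nonzero rational vector $w_J$ in the top exterior power of each subspace $V_J$. For $g\in G(\Ad)$, put
$$
A_v=g_v\gamma g_v^{-1},\qquad h_{J,v}(g)=\log\|g_vw_J\|_v,\qquad h_J(g)=\sum_vh_{J,v}(g).
$$
Here the exterior powers carry the Euclidean norm at infinity and the maximum norm at the primes. We have $h_\emptyset=0$ and $h_{[r]}=\log|\det g|$. For $h\in H(\Ad)$, write $\xi_\tau(h)=\log|\psi_\tau(h)|$. By Lemma~\ref{lem:sub},
\begin{equation}\label{eq:shift}
h_J(gh)=h_J(g)+\sum_{i\in J}\xi_{\tau(i)}(h).
\end{equation}

\begin{lemma}\label{lem:infty}
Let $\mathcal K\subseteq G(\RR)$ be compact, and suppose that $A_\infty/T=g'\gamma_{1/T}g'^{-1}$ with $g'\in\mathcal K$. Then there are real numbers $\alpha_\tau$ such that, for all $J$,
$$
h_{J,\infty}(g)=\sum_{i\in J}\alpha_{\tau(i)}+\tfrac12b(J)L+O_{\mathcal K}(1).
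$$
\end{lemma}
\begin{proof}
Let $g_T$ multiply the basis vector $x^j$ of each summand of $V$ by $T^j$. Then $g_T\gamma g_T^{-1}=T\gamma_{1/T}$, so $g_\infty\in g'g_TH(\RR)$, and we may assume that $g_\infty=g_T$. Put $N_l=\deg q_l$ and $D_l=\deg q_{J,l}$. The $l$th summand of $V_J$ has a basis of polynomials of degrees $N_l-D_l,\ldots,N_l-1$. Hence
$$
\log\|g_Tw_J\|=\frac L2\sum_l\big(D_l(N_l-1)+D_l(N_l-D_l)\big)+O(1).
$$
The first term is additive in $J$, and $\sum_lD_l(N_l-D_l)=b(J)$.
\end{proof}

Let $(J;i,j)$ be admissible. By Lemma~\ref{lem:sub}, $f_j(A_v)$ induces an isomorphism
$$
\varphi_v:g_vV_{J+i+j}/g_vV_{J+j}\longrightarrow g_vV_{J+i}/g_vV_J .
$$
Compute its determinant in orthonormal bases if $v=\infty$, and in bases of the lattices induced by $\ZZ_\ell^n$ if $v=\ell$. Then
\begin{equation}\label{eq:second}
h_{J+i,v}+h_{J+j,v}-h_{J,v}-h_{J+i+j,v}=\log|\det\varphi_v|_v+\log|\theta'|_v,
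\end{equation}
where $\theta'\in\QQ^\times$ depends only on the triple and the vectors $w_J$.

Let $\Omega\subseteq G(\Ad_\fin)/H(\Ad_\fin)$ be the set where all $A_\ell$ are integral, with the measure
$$
\omega_\fin=\prod_\tau\rho_\tau\prod_\ell\frac{|\omega|_\ell}{(1-\ell^{-1})\prod_\tau\zeta_{K_\tau,\ell}(1)} .
$$
On $\Omega$ we have the functions
$$
y(J;i,j)=-\sum_\ell\log|\det\varphi_\ell|_\ell\geq0 .
$$
Let $\mathcal E$ be the set of $i<r$ with $\tau(i)=\tau(i+1)$, so that $|\mathcal E|=r-t$. For $i\in\mathcal E$, put $y_i=y([i-1];i+1,i)$. Let $z$ be the sum of $y(J;i,j)$ over all admissible triples with $\tau(i)\neq\tau(j)$. Finally, let $S$ be the finite set of primes at which $A_\ell$ is not $G(\ZZ_\ell)$-conjugate to $\gamma$, and put $\Theta=\prod_{\ell\in S}(1-\ell^{-1})^{-n}$.

\begin{proposition}\label{prop:finite}
As $L\to\infty$, the image of $L^{t-r}\omega_\fin$ under $((y_i/L)_{i\in\mathcal E},z/L)$ converges vaguely to $\Sg$ times Lebesgue measure on $[0,\infty)^{\mathcal E}\times\{0\}$. For fixed $C$, the integral of $\Theta$ over the part of $\Omega$ where all $y_i\leq CL$ is $O_C(L^{r-t})$.
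\end{proposition}
\begin{proof}
Let $\ell$ be large, and choose an integral $A_\ell$ at random according to $|\omega|_\ell/\sigma_\ell$. Given an admissible triple, apply Lemma~\ref{lem:ind} to an order which lists $J$, then $j$, then $i$. On the lattice in $g_\ell V_{J+i+j}/g_\ell V_J$, the matrices $A_\ell$ and $f_j(A_\ell)$ act as
$$
\begin{bmatrix}Y_j&Z\\0&Y_i\end{bmatrix}\quad\mbox{and}\quad\begin{bmatrix}0&Z'\\0&f_j(Y_i)\end{bmatrix},
$$
where $Z$ is a uniformly distributed matrix over $\ZZ_\ell$, independent of $Y$. The number $|\det\varphi_\ell|_\ell^{-1}$ is the index of the image of the second matrix in its saturation. If $f_i\neq f_j$, then $f_j(Y_i)$ is invertible and the index is $1$.

Suppose that $f_i=f_j=f$. The matrices $Y_i$ and $Y_j$ define free modules of ranks $m_i$ and $m_j$ over $\mathfrak o=\ZZ_\ell[x]/(f)$, which is a product of unramified discrete valuation rings. The map $Z'$ is $\mathfrak o$-linear, because the two displayed matrices commute. If $Z$ is itself $\mathfrak o$-linear, then $Z'=f'(x)Z$, and $f'(x)$ is a unit. So $Z\mapsto Z'$ is a surjective homomorphism onto $M_{m_j,m_i}(\mathfrak o)$, and $Z'$ is uniformly distributed there.

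If $m_i<m_j$, the index is therefore $1$ with probability $1-O(\ell^{-2})$. If $m_i=m_j$, it equals $\ell$ with probability $\pi_i(\ell)/\ell+O(\ell^{-2})$, where $\pi_i(\ell)$ is the number of roots of $f_i$ modulo $\ell$, and it exceeds $\ell$ with probability $O(\ell^{-2})$. The indices occurring in the $y_i$ come from different superdiagonal blocks for the order $1,\ldots,r$, so they are independent. Denote the contributions of $\ell$ to $y_i$ and $z$ by $y_{i,\ell}$ and $z_\ell$. Uniformly for $u_0,u_i\geq0$, the mean of $\exp(-u_0z_\ell-\sum_iu_iy_{i,\ell})$ is then
$$
1+\sum_{i\in\mathcal E}\frac{\pi_i(\ell)(\ell^{-u_i}-1)}{\ell}+O(\ell^{-2})
=\big(1+O(\ell^{-2})\big)\prod_{i\in\mathcal E}\frac{\zeta_{K_i,\ell}(1+u_i)}{\zeta_{K_i,\ell}(1)} .
$$
For every prime, large or not, this mean tends to $1$ as $u\to0$. Multiplying over all primes, we find for fixed positive $u_0,u_i$ that
$$
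\int_\Omega e^{-(u_0z+\sum u_iy_i)/L}\,d\omega_\fin\sim\Sg\prod_{i\in\mathcal E}\frac{\zeta_{K_i}(1+u_i/L)}{\rho_i}\sim\frac{\Sg L^{r-t}}{\prod_{i\in\mathcal E}u_i}.
$$
The continuity theorem for Laplace transforms gives the first assertion.

For large $\ell$, the $G(\ZZ_\ell)$-orbit of $\gamma$ has measure $\ell^{-2a}|G(\mathbb F_\ell)|/|H(\mathbb F_\ell)|=1+O(\ell^{-1})$. By \eqref{eq:sigma}, the event $\ell\in S$ has probability $O(\ell^{-1})$. Inserting $\Theta$ in the integral thus changes each Euler factor by $1+O(\ell^{-2})$. Taking $u_0=0$ and $u_i=1$ proves the second assertion.
\end{proof}

\section{Square matrices with prescribed invariant factors}

In this section we assume that $\gamma$ is not scalar, so that $\gamma_0\neq0$. For a scalar class, both sides of \eqref{eq:intro} are equal to $1$ when $T$ is large.

Let $\LL$ be the space of lattices of covolume one in $\RR^n$, with its invariant probability measure $\mathsf m$. Let $\sys(\Lambda)$ be the length of a shortest nonzero vector of $\Lambda$. The sets $\{\sys\geq\epsilon\}$ are compact. Write $\OO(\Lambda)$ for the set of $A\in\OO(\RR)$ with $A\Lambda\subseteq\Lambda$.

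Give $G(\Ad)$ and $H(\Ad)$ their Tamagawa measures, with convergence factors coming from $\zeta$ and $\prod_\tau\zeta_{K_\tau}$. Both groups have Tamagawa number one, since each is an extension of a product of general linear groups over number fields by a unipotent group \cite{Weil,Sansuc}. For $H$, this means that $\xi=(\xi_\tau)$ carries the measure on $H(\Ad)/H(\QQ)$ to Lebesgue measure on $\RR^t$. For $G$, it means that the part of $G(\Ad)/G(\QQ)$ where $0\leq\log|\det g|\leq1$ has measure one. The quotient measure on $G(\Ad)/H(\Ad)$ is $|\omega|_\infty\times\omega_\fin$.

For $g\in G(\Ad)$, the lattice $g_\infty(\QQ^n\cap g_\fin^{-1}\widehat\ZZ^n)$ has covolume $|\det g|$, and its intersection with $g_\infty V_J$ has covolume $e^{h_J(g)}$. Let $\Lambda_g\in\LL$ be its rescaling. Let $\Rg\subseteq G(\Ad)/H(\QQ)$ be the set where $0\leq\log|\det g|\leq1$ and all $A_\ell$ are integral. Since $\OO(\QQ)=G(\QQ)/H(\QQ)$, unfolding gives
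\begin{equation}\label{eq:unfold}
\int_\LL\sum_{A\in\OO(\Lambda)}\Psi(\Lambda,A)\,d\mathsf m(\Lambda)=\int_\Rg\Psi(\Lambda_g,A_\infty)\,dg\qquad(\Psi\geq0).
\end{equation}
Let $\Rg(\eta)$ be the part of $\Rg$ where $h_J\geq-\eta$ for all $J$. By Minkowski's theorem, for $g\in\Rg$ and $0<\epsilon\leq1$,
\begin{equation}\label{eq:mink}
\sys(\Lambda_g)\geq\epsilon\quad\Longrightarrow\quad g\in\Rg\big(n\log(1/\epsilon)+O(1)\big).
\end{equation}

\begin{lemma}\label{lem:apriori}
If $T\geq 2$, $g\in\Rg(CL)$ and $\|A_\infty\|\leq T^2$, then all $h_J$ and all $y(J;i,j)$ are $O_C(L)$.
\end{lemma}
\begin{proof}
Summing \eqref{eq:second} over all places gives
$$
h_{J+i}+h_{J+j}-h_J-h_{J+i+j}+y(J;i,j)=\log|\det\varphi_\infty|\leq O(L).
$$
As $y\geq0$, all second differences of this form are at most $O(L)$. The number $h_J+h_{[r]\setminus J}-h_{[r]}$ is a telescoping sum of such differences. Hence $h_J\leq O_C(L)$. The displayed inequality now bounds $y(J;i,j)$.
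\end{proof}

Put $c_0=\kappa\Sg/\prod_\tau e_\tau!$.

\begin{proposition}\label{prop:mass}
Let $\Phi\in C_c(M_n(\RR))$ be nonnegative. For fixed $\eta\geq0$,
$$
\lim_{T\to\infty}\frac1{T^aL^{r-1}}\int_{\Rg(\eta)}\Phi(A_\infty/T)\,dg=c_0\,\omega_0(\Phi).
$$
If instead $\eta=CL$, the expression under the limit remains bounded.
\end{proposition}
\begin{proof}
We integrate first along the fibers over $\OO(\RR)\times\Omega$. By \eqref{eq:shift} and Lemma~\ref{lem:apriori}, a fiber is empty unless $y_i,z=O(L)$. On a nonempty fiber, $\xi$ lies in a box of side $O(L)$, and $\sum e_\tau\xi_\tau$ lies in an interval of length one. So the fiber has measure $O(L^{t-1})$. Propositions~\ref{prop:real} and~\ref{prop:finite} now give the second assertion. They also show that, in proving the first, we may assume that $z\leq\delta L$ for a small fixed $\delta$, and that the hypothesis of Lemma~\ref{lem:infty} holds for a large fixed $\mathcal K$.

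Put $\tilde h_J=h_J-\frac12b(J)L$ and $x_i=\tilde h_{[i]}-\tilde h_{[i-1]}$. By Lemma~\ref{lem:infty} and by \eqref{eq:second} at the primes,
$$
\tilde h_{J+i}+\tilde h_{J+j}-\tilde h_J-\tilde h_{J+i+j}=-y(J;i,j)+O(1).
$$
It follows that $x_{i+1}-x_i=y_i+O(1)$ for $i\in\mathcal E$. It also follows that $\tilde h_{J+i}-\tilde h_J$ changes by $O(1+z)$ when blocks of types other than $\tau(i)$ are added to $J$. Consequently, if $J$ consists of the first few blocks of each type, then
\begin{equation}\label{eq:linear}
h_J=\sum_{i\in J}x_i+\tfrac12b(J)L+O(1+z).
\end{equation}
Every subspace $V_J$ arises from such a set $J$.

Along a fiber, $x_i$ is translated by $\xi_{\tau(i)}$, and $\sum x_i=h_{[r]}\in[0,1]$. Add to $x$ a bounded vector, constant on the fiber, to make $x_{i+1}-x_i=y_i$ exact for $i\in\mathcal E$. Then project along $(1,\ldots,1)$ to the hyperplane $\sum x_i=0$, and call the result $x'$. The coordinates of $x'$ increase within each type. So the inequalities defining a dilate of $\Zo$ need only be tested on the sets $J$ in \eqref{eq:linear}. Since $b(J)\geq1$ for $J\neq\emptyset,[r]$, the conditions $h_J\geq-\eta$ are implied by $x'\in(1-C'\delta)L\Zo$ and imply $x'\in(1+C'\delta)L\Zo$, for a constant $C'$ and large $T$.

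The change of variables from $x$ to the first coordinate of each type, together with the differences $x_{i+1}-x_i$ for $i\in\mathcal E$, is unimodular. Hence Lebesgue measure in $(\xi,y)$, restricted to $0\leq h_{[r]}\leq1$, projects to $dx'_1\cdots dx'_{r-1}$. By Proposition~\ref{prop:finite} and Lemma~\ref{lem:zono}, the integral of the fiber measures over $\Omega$ is therefore $(c_0+O(\delta)+o(1))L^{r-1}$, uniformly in $A_\infty$. Integrate over $A_\infty$, let $\delta\to0$, and let $\mathcal K$ increase.
\end{proof}

We next show that little of this mass comes from lattices with a short vector.

\begin{proposition}\label{prop:short}
There is a constant $C_1$ such that, for $0<\epsilon\leq1$ and nonnegative $\Phi\in C_c(M_n(\RR))$,
$$
\limsup_{T\to\infty}\frac1{T^aL^{r-1}}\int_{g\in\Rg(0),\ \sys(\Lambda_g)<\epsilon}\Phi(A_\infty/T)\,dg\leq C_1\epsilon\,\omega_0(\Phi).
$$
\end{proposition}
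\begin{proof}
Let $\mathcal H$ be the part of $H(\Ad)/H(\QQ)$ where $\xi\in[0,1]^t$. Let $\phi$ be the indicator function on $\Ad^n$ of the product of $\widehat\ZZ^n$ and the real ball of radius $3\epsilon$. We claim that, if all $A_\ell$ are integral and $J\neq\emptyset$, then
\begin{equation}\label{eq:siegel}
\int_{\mathcal H}\ \sum_{v\in V,\ Ev=V_J}\phi(ghv)\,dh\ll\Theta\int_{V_J\otimes\Ad}\phi(gv)\,dv\ll\Theta\,\epsilon^{\dim V_J}e^{-h_J(g)} .
\end{equation}
The second inequality follows from the definition of $h_J$.

For the first, note that $\xi$ maps $H(\RR)$ onto $\RR^t$. After replacing $g$ by $gh_0$ with $\xi(h_0)=0$, we may thus assume that $g_\ell\in G(\ZZ_\ell)$ for $\ell\notin S$. The semisimple module $V_J/\mathfrak rV_J$ has finitely many submodules, so it is multiplicity free. Write it as $\bigoplus_\tau K_\tau^{\mu_\tau}$, summed over some of the types. By Nakayama's lemma, $Ev=V_J$ exactly when $v\in V_J$ has nonzero image in every summand. For such $v$ we have $\mathfrak rv=\mathfrak rV_J$, so the unipotent radical $1+\mathfrak r$ of $H$ is transitive on $v+\mathfrak rV_J$.

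Unipotent groups have Tamagawa number one. Averaging over this radical therefore replaces the sum over each such coset by an integral over $\mathfrak rV_J\otimes\Ad$. Let $\bar\phi$ be the function on $(V_J/\mathfrak rV_J)\otimes\Ad$ obtained by integrating $v\mapsto\phi(gv)$ over these cosets. Up to a bounded Jacobian, it remains to average the sum of $\bar\phi$ over $\prod_\tau(K_\tau^{\mu_\tau}\setminus0)$ under the groups $\GL_{\mu_\tau}(\Ad_{K_\tau})$, with determinants of absolute value $\asymp1$. The function $\bar\phi$ is a product over the places of $\QQ$. After adding a fixed finite set to $S$, its factors outside $S$ are the indicator functions of the integral vectors.

We treat the summands one at a time. If $\mu_\tau\geq2$, Siegel's mean value formula \cite{Weil} bounds the average by a constant times the integral over $\Ad_{K_\tau}^{\mu_\tau}$. If $\mu_\tau=1$, the average unfolds to an integral over the ideles $x$ of $K_\tau$ with $|x|\asymp1$. Normalize the local unit groups to have measure one, and fix the component $x_S$ of $x$ at $S\cup\{\infty\}$. The remaining component defines an integral ideal of norm $O(|x_S|)$, and there are $O(|x_S|)$ such ideals. The measure $|x_S|\,d^\times x_S$ is a constant times
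$$
\prod_{\ell\in S}\prod_{\mathfrak l\mid\ell}(1-N\mathfrak l^{-1})^{-1}\,dx_S .
$$
The product of these factors over all $\tau$ is $O(\Theta)$. This proves \eqref{eq:siegel}.

By Lemma~\ref{lem:apriori}, each fiber of $\Rg(0)$ with $\|A_\infty\|\leq T^2$ is covered by $O(L^{t-1})$ sets $g\mathcal H$ with $h_J(g)\geq-O(1)$ for all $J$. It is empty unless all $y_i=O(L)$. Every nonzero $v\in V$ generates one of the $V_J$. So \eqref{eq:siegel} shows that the part of the fiber where $\sys<\epsilon$ has measure $O(\epsilon\,\Theta L^{t-1})$. Now integrate, using Propositions~\ref{prop:real} and~\ref{prop:finite}. None of the implied constants depends on $\Phi$.
\end{proof}

The following proposition uses two known theorems. The first combines Ratner's measure classification \cite{Ratner,Shah98} with \cite[Prop.~3.2]{Shah91}. Let $U\subseteq\SL_n(\RR)$ be generated by one-parameter unipotent subgroups, and let $\nu$ be a $U$-invariant probability measure on $\LL$. Suppose that for $\nu$-almost every $\Lambda$, no proper algebraic subgroup of $\SL_n$ which is rational with respect to $\Lambda$ contains $U$. Then $\nu=\mathsf m$. The second says that an irreducible Lie subalgebra of $\mathfrak{sl}_n(\CC)$ containing a nilpotent matrix of rank one is either $\mathfrak{sl}_n(\CC)$ or a symplectic algebra \cite[Thm.~1.4]{Katz}.

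\begin{proposition}\label{prop:rigid}
Let $\nu$ be a probability measure on $\LL$ which is invariant under the centralizer of $\gamma_0$ in $\SL_n(\RR)$. Suppose that $(g\nu)\{\sys<\epsilon\}\leq C\epsilon$ for all $g\in\SL_n(\RR)$ and $0<\epsilon\leq1$. Then $\nu=\mathsf m$.
\end{proposition}
\begin{proof}
Let $U$ be generated by the groups $\exp(\RR Y)$, where $Y$ is nilpotent and commutes with $\gamma_0$. Since $\gamma_0$ has a Jordan form over $\RR$, the complex span of these $Y$ contains every complex nilpotent matrix commuting with $\gamma_0$. We use the following observation twice. If $\CC^n=W\oplus W'$ with $W,W'$ nonzero and $\gamma_0$-invariant, then $W$ is not $U$-invariant. Indeed, there is a nonzero map $W\to W'$ commuting with $\gamma_0$, and its extension by zero on $W'$ is nilpotent.

Choose a representation of $\SL_2(\RR)$ on $\RR^n$ whose raising operator is $\gamma_0$. Let $\alpha_s$ be the image of $\operatorname{diag}(s,s^{-1})$, which normalizes $U$. Let $W$ be a nonzero proper $U$-invariant subspace of $\RR^n$, and let $w$ span its top exterior power. The raising operator kills $w$, so $w$ is a sum of highest weight vectors. Hence $\alpha_sw$ tends to an $\SL_2$-invariant vector $w_0$ as $s\to0$. If $w_0\neq0$, it represents a subspace invariant under both $U$ and $\SL_2$. Such a subspace has an $\SL_2$-invariant complement, contrary to the observation. So $\alpha_sw\to0$.

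If such a $W$ is rational with respect to $\Lambda$, Minkowski's theorem now gives $\sys(\alpha_s\Lambda)\to0$. By hypothesis and Fatou's lemma, the lattices with this property have $\nu$-measure at most $C\epsilon$ for every $\epsilon$. They therefore form a null set.

Take $\Lambda$ outside this null set, and let $\mathfrak g$ be the Lie algebra of a $\Lambda$-rational subgroup of $\SL_n$ containing $U$. It acts irreducibly on $\Lambda\otimes\QQ$, and hence semisimply on $\CC^n$. By the observation, it acts irreducibly on $\CC^n$. Choose $u\neq0$ in $\ker\gamma_0\cap\operatorname{im}\gamma_0$. For every linear form $u^*$ vanishing on $\operatorname{im}\gamma_0$, the matrix $u\otimes u^*$ is nilpotent and commutes with $\gamma_0$. Thus $\mathfrak g_\CC$ is $\mathfrak{sl}_n$, or else it is symplectic with $n\geq4$.

In a symplectic algebra, the image of an element of rank one determines it up to a scalar. In the second case $\gamma_0$ would therefore have a single Jordan block. But then $\gamma_0^2$ is a nonzero element of $\mathfrak g_\CC$ which is self-adjoint, and this is impossible. So $\mathfrak g_\CC=\mathfrak{sl}_n$, and $\nu=\mathsf m$.
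\end{proof}

\begin{theorem}\label{th:equi}
For every $\Psi\in C_c(\LL\times M_n(\RR))$,
$$
\lim_{T\to\infty}\frac1{T^aL^{r-1}}\int_\LL\sum_{A\in\OO(\Lambda)}\Psi(\Lambda,A/T)\,d\mathsf m(\Lambda)=c_0\iint\Psi\,d\mathsf m\,d\omega_0 .
$$
\end{theorem}
\begin{proof}
The expression under the limit defines a measure $\mu_T$ on $\LL\times M_n(\RR)$. It is invariant under $(\Lambda,X)\mapsto(g\Lambda,gXg^{-1})$ whenever $\det g=\pm1$. By \eqref{eq:unfold}, \eqref{eq:mink} and Proposition~\ref{prop:mass}, the $\mu_T$ are locally uniformly bounded, and any vague limit $\mu$ has projection to $M_n(\RR)$ at most $c_0\omega_0$. By Proposition~\ref{prop:mass} with $\eta=0$ and Proposition~\ref{prop:short}, the restriction of $\mu$ to the compact set $\{\sys\geq\epsilon\}$ has projection at least $(c_0-C_1\epsilon)\omega_0$. So the projection of $\mu$ is exactly $c_0\omega_0$.

The group $\{\det g=\pm1\}$ is transitive on $\OO_0$. Hence there is a probability measure $\nu$ on $\LL$, invariant under the stabilizer of $\gamma_0$, such that the conditional measure of $\mu$ over $g\gamma_0g^{-1}$ is $g\nu$. The lower bound above says that $(g\nu)\{\sys<\epsilon\}\leq C_1\epsilon/c_0$ for almost every $g$. The left side is lower semicontinuous in $g$, so the inequality holds for every $g$. Proposition~\ref{prop:rigid} gives $\nu=\mathsf m$, and so $\mu=c_0\,\mathsf m\times\omega_0$.
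\end{proof}

We can now prove our main result.

\begin{theorem}\label{th:main}
Let $\I=(p_1,\ldots,p_n)$ be the tuple of invariant factors of any matrix in $M_n(\ZZ)$. For every norm on $M_n(\RR)$ and every lattice $\Lambda\subseteq\RR^n$,
$$
\#\{A\in\OO(\Lambda):\|A\|\leq T\}\sim c(\I)\,T^a(\log T)^{r-1}\qquad(T\to\infty).
$$
In particular, $N(n,n;\I;T)\sim c(\I)\,T^a(\log T)^{r-1}$.
\end{theorem}
\begin{proof}
We may assume that the class is not scalar and that $\Lambda\in\LL$. Denote the count by $N(\Lambda,T)$. Given $\delta>0$, all $g$ near the identity satisfy
$$
N(g\Lambda,T/(1+\delta))\leq N(\Lambda,T)\leq N(g\Lambda,(1+\delta)T).
$$
Integrate these inequalities against a continuous probability density on $\LL$ supported near $\Lambda$, and apply Theorem~\ref{th:equi}. All limit points of $N(\Lambda,T)/(T^aL^{r-1})$ then lie between $(1+\delta)^{-a}c_0\sigma_\infty$ and $(1+\delta)^{a}c_0\sigma_\infty$. Let $\delta\to0$.
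\end{proof}

\section{Integral maps defined on a subspace}\label{sec:rect}

From now on we use the norm $\|B\|^2=\sum B_{ij}^2$, and $\beta_j$ denotes the volume of the unit ball in $\RR^j$. In this section $k<n$. The height $\mathrm H(U)$ of a subspace $U\subseteq\QQ^k$ is the covolume of $U\cap\ZZ^k$. There are $O(X^k)$ subspaces of height at most $X$ \cite{Schmidt}, so the series
$$
\mathrm Z_{k,d}(n)=\sum_{U\subseteq\QQ^k,\ \dim U=d}\mathrm H(U)^{-n}
$$
converges. The same series occurs in Katznelson's count of integer matrices of given rank \cite{Katznelson}.

Let $\I=(p_1,\ldots,p_k)$ have total degree $d$, and let $\I_{(d)}$ consist of its last $d$ entries. We use the decomposition underlying the main theorem of \cite{Ram}. A map $B:\QQ^k\to\QQ^n$ has invariant factors $\I$ if and only if its largest invariant subspace $U$ has dimension $d$ and $B|_U$ has invariant factors $\I_{(d)}$ \cite[Thm.~III.1.2]{GKS}. In a basis adapted to an invariant subspace $U$, we can write
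\begin{equation}\label{eq:block}
B=\begin{bmatrix}A_{11}&A_{12}\\0&A_{22}\\0&C\end{bmatrix}.
\end{equation}
Here $U$ is the largest invariant subspace exactly when $(C,A_{22})$ is a zero kernel pair, that is, when $\ker C$ contains no nonzero $A_{22}$-invariant subspace. This is a nonempty Zariski open condition. In particular, $N(n,k;\I;T)\sim\beta_{nk}T^{nk}$ when $d=0$.

\begin{theorem}\label{th:rect}
Suppose that $1\leq d\leq k<n$. Let $a$ and $r$ be the numbers attached to $\I_{(d)}$, and put $s=n(k-d)$. Then
$$
N(n,k;\I;T)\sim\mathrm Z_{k,d}(n)\,c(\I_{(d)})\,\frac{\beta_{a+s}}{\beta_a}\,T^{a+s}(\log T)^{r-1}.
$$
\end{theorem}
\begin{proof}
For $d=k$ this is Theorem~\ref{th:main}, so let $k'=k-d>0$. First fix $U$ and the restriction $A=B|_U$. Let $U^\perp$ be the orthogonal complement of $U$ in $\RR^k$. Then $\|B\|^2=\|A\|^2+\|B|_{U^\perp}\|^2$. As $B$ runs over the integral extensions of $A$, the map $B|_{U^\perp}$ runs over a translate of the lattice $\ZZ^n\otimes(\ZZ^k\cap U^\perp)$, which has rank $s$ and covolume $\mathrm H(U)^n$. The zero kernel condition excludes $O_U(T^{s-1})$ extensions of norm at most $T$. So $A$ contributes
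$$
\beta_s\mathrm H(U)^{-n}(T^2-\|A\|^2)^{s/2}+O_U(T^{s-1}).
$$
Sum over $A$ by partial summation, applying Theorem~\ref{th:main} to the lattice $U\cap\ZZ^k$. The contribution of $U$ is asymptotic to
$$
\mathrm H(U)^{-n}c(\I_{(d)})\frac{\beta_{a+s}}{\beta_a}T^{a+s}L^{r-1}.
$$
It now suffices to prove that, for $R\geq4$, the matrices with $\mathrm H(U)\geq R$ contribute
\begin{equation}\label{eq:tail}
O\big((R^{-1/2}+T^{-1/2})\,T^{a+s}L^{r-1}\big).
\end{equation}
Note that $\mathrm H(U)\leq T^{O(1)}$, since $U$ is defined by linear equations whose coefficients are polynomials in the entries of $B$.

Let $G_1=\SL_k\ltimes M_{k,n-k}$ be the subgroup of $\SL_n$ preserving $\RR^k$ and acting trivially on $\RR^n/\RR^k$. It acts on maps $\RR^k\to\RR^n$ by conjugation and preserves their invariant factors. For $g$ in a small fixed neighborhood of the identity in $G_1(\RR)$, our count is at most the corresponding count for the lattice $\Lambda=g\ZZ^n$, with $2T$ and $R/2$ in place of $T$ and $R$. We average over this neighborhood and unfold the sum over $U$, on which $G_1(\ZZ)$ is transitive.

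Put $\Lambda_1=\Lambda\cap U$ and $\Lambda_2=(\Lambda\cap\RR^k)/\Lambda_1$, of covolumes $X$ and $X^{-1}$. In Iwasawa coordinates, the unfolded measure is a constant times
$$
X^k\,\frac{dX}X\,d\mathsf m(\Lambda_1)\,d\mathsf m(\Lambda_2)\,dY\,dQ_1\,dQ_2 .
$$
Here $\mathsf m$ is applied to the rescaled lattices. The matrices $Y,Q_1,Q_2$ are the $(1,2)$, $(1,3)$ and $(2,3)$ blocks of a unipotent matrix, with entries in $[0,1]$. We retain only the following restrictions: $R/2\leq X\leq T^{O(1)}$, and the nonzero vectors of $\Lambda_1$ and of the dual lattice $\Lambda_2^*$ have length $\gg1$.

The unipotent matrix replaces the integer blocks $A_{12}$ and $A_{22}$ in \eqref{eq:block} by
$$
A_{12}+YA_{22}-A_{11}Y+Q_1C\quad\mbox{and}\quad A_{22}+Q_2C .
$$
The integral linear map $(Y,Q_1)\mapsto YA_{22}-A_{11}Y+Q_1C$ is surjective over $\RR$. Indeed, a matrix $W$ annihilating its image under the trace pairing satisfies $A_{22}W=WA_{11}$ and $CW=0$, so $W=0$ by the zero kernel condition. This map therefore carries Haar measure to Haar measure on the corresponding tori. It follows that the mean number of choices of $A_{12}$ is $O(T^{dk'}X^{-k})$.

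The rescaling of $\Lambda_1$ has $\sys\geq T^{-O(1)}$. By \eqref{eq:unfold}, \eqref{eq:mink} and the second assertion of Proposition~\ref{prop:mass}, the integral over $\Lambda_1$ of the number of choices of $A_{11}$ is $O(T^aL^{r-1})$. For a scalar class this bound is trivial.

Finally, let $\lambda_1\leq\cdots\leq\lambda_{k'}$ be the successive minima of $\Lambda_2^*$. They are $\gg1$ and their product is $\asymp X$. Confine each of them to a dyadic interval. This can be done in $O((\log X)^{k'})$ ways, and by reduction theory each choice has measure $O(\prod_{i<j}\lambda_i/\lambda_j)$. Using a reduced basis, we see that the number of choices of $C$ is
$$
\ll\prod_i(1+T/\lambda_i)^{n-k}\ll\frac{T^{(n-k)k'}}{\min(X,T)} .
$$
Given $C$ and $Q_2$, the number of choices of $A_{22}$ is
$$
\ll\prod_{i,j}(1+T\lambda_i/\lambda_j)\ll T^{k'^2}\prod_{i<j}\lambda_j/\lambda_i .
$$
Since $dk'+(n-k)k'+k'^2=s$, the total is
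$$
\ll T^{a+s}L^{r-1}\int_{R/2}^{T^{O(1)}}\frac{(\log X)^{k'}}{\min(X,T)}\,\frac{dX}X,
$$
which proves \eqref{eq:tail}.
\end{proof}

The following is an integral counterpart of the extension of the Gerstenhaber--Reiner formula given in \cite{Ram}.

\begin{corollary}
Let $f\in\ZZ[x]$ be monic of degree $d$, where $1\leq d\leq k<n$, and let $r$ be its number of irreducible factors, counted with multiplicity. The number of $B\in M_{n,k}(\ZZ)$ with $\|B\|\leq T$ and $\delta_k=f$ is asymptotic to $N(n,k;(1,\ldots,1,f);T)$. It is therefore asymptotic to a positive constant times
$T^{\binom d2+n(k-d)}(\log T)^{r-1}$.
\end{corollary}
\begin{proof}
There are finitely many tuples with product $f$, and all except $(1,\ldots,1,f)$ have $a<\binom d2$.
\end{proof}

\section{Nilpotent matrices of a given Jordan type}\label{sec:nil}

When all eigenvalues are integers, the constant can be written in closed form. Put
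$$
\Xi(m)=\prod_{j=2}^m\pi^{-j/2}\,\Gamma(j/2)\,\zeta(j).
$$

\begin{theorem}\label{th:split}
If all roots of $p_n$ are integers, then
$$
c(\I)=\frac{\beta_a}{r\prod_\tau e_\tau!}\cdot\frac{\prod_{i=1}^r\Xi(m_i)}{\Xi(n)}\cdot\prod_{j=2}^r\Big(\sum_{i=1}^r\min(m_i,m_j)\Big).
$$
\end{theorem}
\begin{proof}
Each $\OO_i$ is a point and $\dim\mathfrak n=a$. Lemma~\ref{lem:ind} gives $\sigma_\ell=|\theta|_\ell\vol_\ell$ and $\sigma_\infty=|\theta|_\infty\vol_\infty\beta_a$. The factors $|\theta|_v$ cancel by the product formula, and
$$
\vol_\infty\prod_\ell\vol_\ell\,(1-\ell^{-1})^{r-1}=\frac{\prod_i\Xi(m_i)}{\Xi(n)} .
$$
Substitute this and \eqref{eq:kappa} in \eqref{eq:c}.
\end{proof}

\begin{corollary}
Let $\lambda$ be a partition of $n$ with conjugate $\lambda'$, and put $a=\frac12\big(n^2-\sum_i\lambda_i'^2\big)$. The number of nilpotent matrices in $M_n(\ZZ)$ of Jordan type $\lambda$ and norm at most $T$ is asymptotic to
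$$
\frac{\beta_a\prod_{j=2}^{\lambda_1}\sum_i\min(\lambda_i',\lambda_j')}{\lambda_1\prod_j(\lambda_j-\lambda_{j+1})!}\cdot\frac{\prod_i\Xi(\lambda_i')}{\Xi(n)}\;T^a(\log T)^{\lambda_1-1}.
$$
\end{corollary}
\begin{proof}
The blocks are $(x,\lambda_i')$ for $1\leq i\leq\lambda_1$, and $(x,j)$ occurs $\lambda_j-\lambda_{j+1}$ times. Apply Theorems~\ref{th:main} and~\ref{th:split}.
\end{proof}

\begin{remark}
For $n=2$ the formula gives $(6/\pi)T\log T$. This can be checked directly, since the nonzero nilpotent matrices are the nonzero integer multiples of $v(v^\perp)^{\mathsf T}$, with $v$ primitive and determined up to sign. For $n=4$, the Jordan types $(2,1,1)$, $(2,2)$, $(3,1)$ and $(4)$ give, respectively,
$$
\frac{120}{\pi}T^3\log T,\qquad\frac{15\pi^2}{\zeta(3)}T^4\log T,\qquad\frac{144\pi}{\zeta(3)}T^5(\log T)^2,\qquad\frac{120\pi}{\zeta(3)}T^6(\log T)^3 .
$$
\end{remark}

\end{document}
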